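\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\title[Rational connectedness and point insertions]
{Symplectic rational connectedness and the number of point insertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the notions of $k$-point rational connectedness of symplectic manifolds are not all equivalent. For every $k\ge2$ we construct a closed simply connected symplectic $22$-manifold which has a nonzero genus zero primary Gromov-Witten invariant with $k$ point insertions, and none with more than $12k$.
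\end{abstract}

\maketitle

\section{\bf Introduction}

A smooth complex projective variety is rationally connected if two general points lie on a rational curve. By a basic theorem of Koll\'ar, Miyaoka and Mori \cite{KMM}, the number two plays no special role: any finite set of points of such a variety lies on a rational curve. In symplectic geometry, the existence of curves is replaced by the nonvanishing of Gromov-Witten invariants. Koll\'ar and Ruan \cite{Kollar, Ruan} proved that a uniruled projective manifold has a nonzero genus zero invariant with one point insertion. One can even take an invariant with three insertions, all of even degree \cite{H-L-R}.

Following Hu and Ruan \cite{H-R}, a closed symplectic manifold $M$ is called {\it $k$-point rationally connected} if some genus zero primary invariant
\[
\langle\,\underbrace{\pt,\ldots,\pt}_{k},\gamma_1,\ldots,\gamma_m\rangle^M_\beta,
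\qquad \gamma_i\in H^*(M),
\]
is nonzero. For $k=2$ one simply says {\it rationally connected}. Such invariants have been studied in connection with Koll\'ar's conjecture that rational connectedness of projective manifolds is preserved by symplectic deformation; see Voisin \cite{Voisin}, Tian \cite{Tian} and Wu \cite{Wu}. Tausik \cite{Tausik} found nonzero two-point invariants on toric varieties. Wu and Zhou \cite{W-Z} found them on rationally connected threefolds, with even insertions only. Li and Pusey-Nazzaro \cite{L-P} showed that an integral version of a $k$-point invariant is divisible by $|\pi_1(M)|^{k-1}$.

It is natural to ask for the symplectic form of the theorem of Koll\'ar, Miyaoka and Mori. Is a rationally connected symplectic manifold $k$-point rationally connected for every $k$? If two points are not enough, is some larger fixed number enough? To our knowledge neither question has been settled. In this paper we answer both in the negative. For each $k\ge2$ we construct a simply connected manifold $M_k$ of real dimension $22$ which is $k$-point rationally connected but not $(12k+1)$-point rationally connected. Moreover, every nonzero invariant of $M_k$ with two point insertions has at least two odd insertions. So rational connectedness cannot in general be detected by even classes, or by the small quantum square of the point class.

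The manifolds $M_k$ are blowups of projective manifolds along symplectic submanifolds given by Gromov's $h$-principle. This way of producing examples goes back to McDuff \cite{McDuff}. To find their invariants we degenerate both a manifold and its blowup and compare the two degeneration formulae \cite{L-R, I-P}, as in the work of Hu \cite{Hu}, Maulik and Pandharipande \cite{M-P}, and Hu, Li and Ruan \cite{H-L-R}. The last two papers relate absolute and relative invariants by a triangular system. In genus zero we solve this system by a sum over trees. A different description of the genus zero theory of a blowup is the decomposition theorem of Iritani \cite{Iritani}; see Cai \cite{Cai} for the symplectic case. We choose the centers so that, in every tree with more than one point insertion, each point needs an odd insertion of its own. Since an odd class cannot be inserted twice, this bounds the number of points.

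Section 2 fixes the notation and recalls the degeneration formula and the other results we use. In section 3, we prove the tree formula for a symplectic blowup and evaluate one family of its terms. In section 4, we construct $M_k$ and prove the main result, Theorem \ref{main}.

\section{\bf Preliminaries}

Cohomology has rational coefficients, and curve classes are taken modulo torsion. We write $\deg$ for half the degree of a class and $\dim$ for half the real dimension. All Gromov-Witten invariants count connected curves of genus zero. For a closed symplectic manifold $X$ of dimension $n$, the invariant $\langle\psi^{k_1}\alpha_1,\ldots,\psi^{k_m}\alpha_m\rangle^X_\beta$ is graded symmetric, and it vanishes unless
\begin{equation}\label{dim}
\sum_i(k_i+\deg\alpha_i-1)=n-3+c_1(X)\cdot\beta .
\end{equation}
We call $k_i+\deg\alpha_i-1$ the {\it weight} of the insertion. A nonzero invariant, absolute or relative, has an even number of odd insertions. Tensors are contracted with the Koszul sign rule.

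Let $F$ and $N$ be projective manifolds, and assume that $N$ contains no rational curves. The spaces of stable maps to $F\times N$ are then the products of those of $F$ with $N$, and have the same obstruction theory. Thus only classes $\beta\in H_2(F)$ occur, and
\begin{equation}\label{product}
\big\langle\psi^{k_1}(\varphi_1\otimes\nu_1),\ldots,\psi^{k_m}(\varphi_m\otimes\nu_m)\big\rangle^{F\times N}_\beta
=\pm\big\langle\psi^{k_1}\varphi_1,\ldots,\psi^{k_m}\varphi_m\big\rangle^F_\beta\int_N\nu_1\cdots\nu_m .
\end{equation}

Let $i\colon S\to X$ be a closed symplectic submanifold, not necessarily connected, whose normal bundle $\cN$ has complex rank $c\ge2$. Let $\rho\colon\tilde X\to X$ be a small symplectic blowup along $S$. Denote by $j\colon E\to\tilde X$ the exceptional divisor and by $\xi$ the hyperplane class of $E=\PP(\cN)$. Then
\begin{equation}\label{cohomology}
H^*(\tilde X)=\rho^*H^*(X)\oplus\bigoplus_{b=0}^{c-2}j_*\big(\xi^bH^*(S)\big).
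\end{equation}
A class $\tilde\beta\in H_2(\tilde X)$ is determined by $\rho_*\tilde\beta$ and by its {\it $E$-degree}, that is, its intersection numbers with the components of $E$.

Put $Y=\PP(\cN\oplus\C)$, with zero section $S$ and divisor at infinity $E_\infty\cong E$. Let $\tilde Y$ be the blowup of $Y$ along $S$, with exceptional divisor $E_0\cong E$. Symplectic cutting degenerates $X$ to $\tilde X\cup_EY$, and $\tilde X$ to $\tilde X\cup_E\tilde Y$. Put
\[
\cH=\bigoplus_{\mu\ge1}H^*(E),
\]
where $\mu$ stands for the contact order. We regard the relative invariants as tensors, and call them vertices.

\begin{itemize}
\item An {\it $R$-vertex} is an invariant of $(\tilde X,E)$. It may carry {\it markings} $\alpha\in H^*(X)$, inserted as $\rho^*\alpha$. Its relative insertions are {\it inputs} from $\cH$.
\item A {\it $Y$-vertex} is an invariant of $(Y,E_\infty)$. It may carry markings $\alpha\in H^*(X)$, inserted as the pullback of $i^*\alpha$. It has inputs $\psi^k\delta\in H^*(S)[\psi]$, where $\delta$ is pushed forward by the zero section. Each relative insertion of contact order $\mu$ is contracted with $\mu$ times the diagonal of $E$, and so becomes an {\it output} in $\cH$.
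\item A {\it $\tilde Y$-vertex} is an invariant of $(\tilde Y,E_\infty)$. It has markings $\alpha\in H^*(X)$ and outputs as before, and no inputs. It may also carry markings $\epsilon\in H^*(E)$, pushed forward from $E_0$. Its $E$-degree is computed with $E_0$.
\end{itemize}

The curve class of a vertex has an image in $H_2(X)$, its {\it $X$-class}. A $Y$-vertex or $\tilde Y$-vertex also has an {\it $S$-class} in $H_2(S)$, and it is {\it vertical} if that class is zero. The class of an $R$-vertex has nonnegative $E$-degree. So if a nonzero $R$-vertex has nonzero curve class, its $X$-class has positive area.

In genus zero the degeneration formula \cite{L-R, I-P}, in the form with descendents used in \cite{H-L-R}, says the following.

\begin{enumerate}
\item[(D1)] The invariant $\langle\alpha_1,\ldots,\alpha_m,\psi^{k_1}i_*\delta_1,\ldots,\psi^{k_r}i_*\delta_r\rangle^X_\beta$ is a finite sum over trees of $R$-vertices and $Y$-vertices whose $X$-classes add up to $\beta$.
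\item[(D2)] The invariant $\langle\rho^*\alpha_1,\ldots,\rho^*\alpha_m,j_*\epsilon_1,\ldots,j_*\epsilon_r\rangle^{\tilde X}_{\tilde\beta}$ is a finite sum over trees of $R$-vertices and $\tilde Y$-vertices whose $X$-classes add up to $\rho_*\tilde\beta$. The $E$-degrees of the $\tilde Y$-vertices add up to that of $\tilde\beta$.
\end{enumerate}
In both sums the edges match all outputs with all inputs of the $R$-vertices. The given insertions are distributed in all possible ways, and each tree is weighted by the inverse order of its automorphism group.

We say that a vertex is {\it linear} over a ring of cohomology classes if a factor from this ring can be moved from any insertion, absolute or relative, to any other.

\begin{lemma}\label{local}
Assume that $S$ is connected and K\"ahler. Let $\pi\colon S\to B$ be a holomorphic map to a compact complex manifold without rational curves. For $Y$-vertices and $\tilde Y$-vertices the following hold.
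\begin{enumerate}
\item[(i)] The $S$-class of a nonzero vertex is zero or a sum of classes of rational curves. Every vertex is $H^*(B)$-linear. A vertical vertex is $H^*(S)$-linear, and this holds for any symplectic $S$.
\item[(ii)] Suppose that $\pi$ is a product near $b\in B$. If one insertion contains the factor $\pi^*\pt_B$, then the vertex equals the corresponding vertex for $(S_b,\cN|_{S_b})$, with this factor removed and all insertions restricted to the fiber.
\end{enumerate}
\end{lemma}

\begin{proof}
A unitary connection on $\cN$ gives almost complex structures on $Y$ and $\tilde Y$ for which the projections to $S$ are holomorphic. A connected relative stable map of genus zero then lies over one point of $B$. If it is vertical, it lies over one point of $S$. So the evaluation maps agree after projection, which gives (i).

For (ii), take the connection to be pulled back from $S_b$ over a ball $U$ around $b$. The part of the moduli space over $U$ is the product of $U$ with the moduli space of the fiber, and it has the same obstruction spaces. Now represent $\pt_B$ by a form supported in $U$.
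\end{proof}

The vertical $Y$-vertices with one input, one output and no markings add up to a map
\[
L\colon H^*(S)[\psi]\longrightarrow\cH .
\]

\begin{lemma}\label{L}
The map $L$ is an $H^*(S)$-linear isomorphism. A vertical $Y$-vertex with nonzero curve class and no inputs vanishes.
\end{lemma}

\begin{proof}
For $k=c(\mu-1)+b$ with $0\le b<c$, let $\eta_k$ be the element $\xi^b$ of the $\mu$-th summand of $\cH$. The $\eta_k$ form a basis of $\cH$ over $H^*(S)$. By Lemma \ref{local} and the dimension formula,
\[
L(\psi^k\delta)=\sum_{k'\le k}\delta\,\lambda_{k,k'}\,\eta_{k'},\qquad \lambda_{k,k'}\in H^{2(k-k')}(S).
\]
The number $\lambda_{k,k}$ is $\mu$ times the degree $\mu$ invariant $\langle\psi^k\pt\,|\,(\mu,\xi^{c-1-b})\rangle$ of $(\PP^c,\PP^{c-1})$. These invariants are computed in \cite[Theorem 7.1]{H-L-R}, and they are nonzero. Hence $L$ is bijective.

A vertical $Y$-vertex with nonzero class has $l\ge1$ outputs, and its virtual dimension is at least $n-3+l(c+1)$. If there are no inputs, collect all classes from $S$ into one factor. The insertions then have total degree at most $(n-c)+l(c-1)$, which is smaller.
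\end{proof}

We finish the section with two facts from topology. The first is Gromov's $h$-principle (\cite[3.4.2]{Gromov}, \cite[Theorem 12.1.1]{E-M}), in a range where its formal hypotheses hold automatically.

\begin{lemma}\label{hprinciple}
Let $(S,\omega_S)$ and $(X,\omega_X)$ be closed symplectic manifolds with $\dim X>2\dim S$. Every continuous map $S\to X$ which pulls $[\omega_X]$ back to $[\omega_S]$ is homotopic to an embedding which pulls $\omega_X$ back to $\omega_S$.
\end{lemma}

\begin{lemma}\label{realize}
Let $S$ and $N$ be connected compact K\"ahler manifolds. Assume that $N$ is simply connected and has torsion free homology. For every homomorphism of graded rings $\phi\colon H^*(N)\to H^*(S)$ there are an integer $t\neq0$ and a continuous map $f\colon S\to N$ such that $f^*=t^r\phi$ on $H^r(N)$ for all $r$.
\end{lemma}

\begin{proof}
Both manifolds are formal \cite{DGMS}. So $\phi$ is induced by a map from $S$ to the rationalization of $N$. Since $N$ is formal and simply connected, every positive integer $m$ has a nonzero multiple $t_m$ such that some self-map of $N$ acts by $t_m^r$ on $H^r(N)$; see \cite[\S12]{Sullivan} and \cite{Shiga}. The mapping telescope of these self-maps is a rationalization of $N$. A map from the compact space $S$ factors through a finite stage of the telescope, and this gives $f$.
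\end{proof}

\section{\bf Blowup along a submanifold and a tree formula}

In this section we eliminate the $R$-vertices from (D1) and (D2). We keep the notation of section 2.

An {\it $X$-vertex} is an absolute invariant of $X$ in a nonzero class. It has markings $\alpha\in H^*(X)$, inputs $\psi^k\delta$ inserted as $\psi^ki_*\delta$, and no outputs. A $Y$-vertex is {\it essential} if its curve class is nonzero and it is not one of the vertices defining $L$.

A {\it blowup tree} is a tree made of $X$-vertices, essential $Y$-vertices and $\tilde Y$-vertices. Each edge runs from an output to an input and carries the map $L^{-1}$. No input or output is left free. The {\it value} of the tree is the contraction of its tensors, multiplied by $-1$ for each $Y$-vertex and divided by the order of its automorphism group.

\begin{theorem}\label{tree}
For $\tilde\beta\neq0$, the invariant
\[
\langle\rho^*\alpha_1,\ldots,\rho^*\alpha_m,j_*\epsilon_1,\ldots,j_*\epsilon_r\rangle^{\tilde X}_{\tilde\beta}
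\]
is the sum of the values of the blowup trees with markings $\alpha_1,\ldots,\alpha_m,\epsilon_1,\ldots,\epsilon_r$, with total $X$-class $\rho_*\tilde\beta$, and with the same $E$-degree as $\tilde\beta$. Only finitely many of these values are nonzero.
\end{theorem}

\begin{proof}
We begin with finiteness. The $X$-vertices and the nonvertical vertices have positive area. By Gromov compactness their number is bounded, and their $X$-classes and $S$-classes range over a finite set.

Every other vertex has an output, unless it is the whole tree. Let $l_v$ be the number of outputs of a vertex $v$. In a tree $\sum_v(1-l_v)=1$, and so $\sum_v|1-l_v|$ is bounded.

Give an edge carrying $\psi^k\delta$ the weight of $\psi^ki_*\delta$, namely
\begin{equation}\label{weight}
w=k+\deg\delta+c-1\ge c-1\ge1 .
\end{equation}
For an $X$-vertex or a $Y$-vertex $v$ with $X$-class $\beta_v$, the dimension formula reads
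\begin{equation}\label{balance}
\sum_{\rm inputs}w-\sum_{\rm outputs}w=(1-l_v)(n-3)+c_1(X)\cdot\beta_v-\sum_{\rm markings}(\deg\alpha-1).
\end{equation}
For a $Y$-vertex this uses $c_1(Y)=i^*c_1(X)+(c+1)[E_\infty]$. Summing \eqref{balance} over all these vertices bounds the total weight of the outputs of the $\tilde Y$-vertices. By \eqref{weight}, the number of $\tilde Y$-vertices is bounded.

By Lemma \ref{L}, the number of vertices without inputs is now bounded. Counting edges as before bounds the number of vertices with two or more inputs. An essential $Y$-vertex with one input and one output is nonvertical or has a marking. So the size of the tree is bounded. Following the edges in their direction, \eqref{balance} bounds all weights, and hence all contact orders. Finally, the class of a $Y$-vertex or $\tilde Y$-vertex is determined by its $S$-class, its contact orders and the dimension formula. This proves finiteness.

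Now substitute (D1) for every $X$-vertex. The argument above also bounds the terms of this expansion, since it used only the areas and dimensions of the $X$-vertices. Each nonessential $Y$-vertex which appears is a copy of $L$, and it cancels the $L^{-1}$ on its incoming edge.

We obtain a sum over trees of $R$-vertices, essential $Y$-vertices and $\tilde Y$-vertices. Each output goes either directly to an $R$-vertex, or through $L^{-1}$ to a $Y$-vertex. Each $Y$-vertex has a sign: it is $-$ if the vertex was in the blowup tree, and $+$ if it came from (D1).

Fix such a tree and forget the signs. The sign $-$ is allowed at every $Y$-vertex. The sign $+$ is allowed exactly when all outputs of the vertex go to $R$-vertices. Indeed, given any such choice, the $X$-vertices are recovered as the connected pieces formed by the $R$-vertices, the $Y$-vertices with sign $+$, and the edges leaving the latter. These pieces have nonzero $X$-class, by positivity of area.

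If the tree has a $Y$-vertex, we may follow edges from one $Y$-vertex to another until we reach one whose outputs all go to $R$-vertices. Its two signs cancel. So only the trees without $Y$-vertices remain, and their sum is (D2).
\end{proof}

A {\it cluster} of a blowup tree is a connected component of what is left after deleting the $X$-vertices. It lies over one component of $S$. By the {\it edges} of a cluster we mean those which join it to $X$-vertices. Let $\{e\}$ and $\{e^\vee\}$ be dual bases of $H^*(X)$. If such an edge carries $\psi^k\delta$, we expand
\[
i_*\delta=\sum_e\pm\Big(\int_S\delta\cdot i^*e^\vee\Big)e .
\]
In the term indexed by $e$, we say that the $X$-vertex {\it receives} $\psi^ke$ and that the cluster {\it receives} $i^*e^\vee$.

Since $L^{-1}$ is $H^*(S)$-linear and commutes with restriction to a fiber, Lemma \ref{local} holds for clusters as well. Here the insertions of a cluster are its markings and the classes it receives.

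We need the value of one family of clusters. Take $S=\PP^1$ with point class $h$, and let $\cN$ have rank $c\ge3$ and degree $-ac$, where $a\ge2$. Consider the clusters with $S$-class $[\PP^1]$, with $E$-degree $1-a$, with the single marking $h\in H^2(E)$, and with $a$ labelled edges. Assume that each edge has $k=0$ and that the cluster receives $h$ along it. Let $\kappa_a$ be the sum of their values.

\begin{lemma}\label{kappa}
$\kappa_a=(-1)^{a-1}$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{tree} to $X=\PP(\cO(-a)^{\oplus c}\oplus\cO)$ and its zero section $S$. The Mori cone of $X$ is spanned by $[S]$ and a line $\ell$ in a fiber. Let $\tilde\beta$ have $\rho_*\tilde\beta=[S]+a\ell$ and $E$-degree $1-a$. Put
\[
I=\langle\,\underbrace{\pt,\ldots,\pt}_{a},j_*h\rangle^{\tilde X}_{\tilde\beta}.
\]

\noindent{\bf Claim:} $I=\kappa_a$.

The point class restricts to zero on $S$, so the points lie on $X$-vertices. The marking $h$ lies in a cluster, so every $X$-vertex has an edge. An $X$-vertex of fiber class carries at most one point.

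Suppose that an $X$-vertex has class $[S]+d\ell$, where $0\le d\le a$. The other $X$-vertices carry at most $a-d$ points, so this one carries at least $d$. By \eqref{dim} and \eqref{weight},
\[
dc+(c-1)\le(c-2)+(2-ac)+d(c+1).
\]
Thus $ac-1\le d\le a$, which is impossible.

So there are exactly $a$ $X$-vertices, each of class $\ell$ and with one point. By \eqref{dim}, each has a single edge and equals $\langle\pt,[S]\rangle_\ell=1$. The rest of the tree is one cluster of the kind counted by $\kappa_a$. This proves the claim.

We compute $I$ with the Seidel representation \cite{Seidel}. The manifold $\tilde X$ is a Hamiltonian fibration over $\PP^1$ whose fiber $Z$ is $\PP^c$ blown up at a point. Write $H$ and $E$ for the hyperplane class and the exceptional divisor of $Z$, and put $\xi=H-E$. Let $e$ be a line in $E$, and put $f=\ell-e$.

The fibration comes from the $a$-th power of the circle action which fixes $E$ with normal weight $-1$. Since $Z$ is Fano, the Seidel element of this action is $E$ when it is normalized by a constant section in $E$ \cite[Theorem 1.10]{M-T}. Let $\sigma$ be such a section of $\tilde X$, and let $\iota\colon Z\to\tilde X$ be the inclusion of a fiber. By the gluing rule for section classes \cite[\S11.4]{M-S},
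\[
\sum_{\beta\in H_2(Z)}\langle\iota_*\gamma_1,\ldots,\iota_*\gamma_m\rangle^{\tilde X}_{\sigma+\beta}\,q^\beta
=\int_ZE^{*a}*\gamma_1*\cdots*\gamma_m .
\]
The section $\sigma$ has $E$-degree $-a$, so $\tilde\beta=\sigma+af+(a-1)e$.

In the quantum cohomology of $Z$ we have
\[
E*H=q^f,\qquad \xi^{*c}=q^eE,\qquad H*\xi^{*(c-1)}=\pt .
\]
The first two are Batyrev's relations \cite[\S11.3]{M-S}. In the third, corrections could only come from $e$ and from multiples of $f$. The latter vanish because $\xi\cdot f=0$. The former vanishes because $H\cdot e=0$ and lines in $E$ miss a general point. Therefore
\[
E^{*a}*\pt^{*a}*E=q^{af}\,\xi^{*a(c-1)}*E .
\]
Now $\xi^{*(c-1)}*E=\pt-q^eE$ and $\xi*\pt=q^{e+f}$. By induction,
\[
\xi^{*a(c-1)}*E\equiv(-q^e)^{a-1}(\pt-q^eE)\pmod{q^f}.
\]
Integrating over $Z$ gives $I=(-1)^{a-1}$.
\end{proof}

\section{\bf Blowup of a product and the number of point insertions}

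Fix $k\ge2$. Let $\Gamma$ be a tree with $k$ leaves and $k-2$ trivalent nodes. It has $2k-3$ edges. We shall blow up a product $X=F\times N$ along one submanifold $S_v$ for each node $v$ of $\Gamma$, the leaves included.

Let $N\subset\PP^4$ be a very general hypersurface of degree $m\ge7$, with $m$ so large that $b_3(N)\ge4k-6$. It contains no rational curves \cite{Clemens}. It is simply connected and has torsion free homology. Its cohomology is spanned by $1,A,A^2,\pt_N$ and $V=H^3(N)$, where $A$ is the hyperplane class, $A^3=m\,\pt_N$ and $A\cdot V=0$. To the half-edges of $\Gamma$ we attach distinct elements $\theta$ of a symplectic basis of $V$. We do this so that $\int_N\theta\theta'\ne0$ exactly when the two half-edges form an edge.

Let $F$ be the blowup of $\PP^8$ along a linear $\PP^3$. Denote by $H$ the hyperplane class, by $G$ the exceptional divisor, and by $\ell$ the class of a general line. Then $c_1(F)=9H-4G$. Curves of $H$-degree zero lie in $G$. The only connected curve of $H$-degree one through two general points is the line joining them, and $\langle\pt,\pt\rangle^F_\ell=1$.

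The manifold $F$ is a $\PP^4$-bundle over $\PP^4$. So $\pi_2(F)=\Z^2$ is its only nonzero homotopy group in degrees at most $8$. Hence any two integral classes of degree two on an $8$-manifold are the pullbacks of $H$ and $G$ by some map to $F$.

For each node $v$ we now define a projective fourfold $S_v$, a morphism $S_v\to B_v$ with general fiber $\PP^1$, a ring homomorphism $\phi_v\colon H^*(N)\to H^*(S_v)$, an odd class $\epsilon_v$, and an integer $a_v$. The point class of $\PP^1$ is always denoted by $h$.

\smallskip
{\it Suppose that $v$ is a leaf,} with half-edge class $\theta$. Let $C$ be a curve of genus $b_3(N)/2$. Choose a linear isomorphism $u\mapsto\bar u$ from $V$ to $H^1(C)$ such that
\[
\int_C\bar u\,\bar u'=-\frac1{2m}\int_Nuu' .
\]
Let $T$ and $T'$ be elliptic curves. Let $\tau$ be the point class of $T$, and let $x,y$ be a basis of $H^1(T')$ with $xy=\pt_{T'}$. Put
\[
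S_v={\rm Bl}_o(\PP^1\times C\times T)\times T',\qquad B_v=C\times T\times T',\qquad \epsilon_v=hy,\qquad a_v=2,
\]
where $o$ is a point. Let $D$ be the exceptional divisor, and let $p\in H^4(B_v)$ be the point class of $C\times T$. Define
\begin{equation}\label{leaf}
\phi_v(A)=D,\qquad \phi_v(\pt_N)=\frac{hp}{m},\qquad
\phi_v(u)=(h-\tau)\,\bar u+(h+\tau)\,x\int_Nu\theta\quad(u\in V).
\end{equation}
This is a ring homomorphism. Indeed, $D^3=hp$ and $Dh=D\tau=0$. Also $(h-\tau)(h+\tau)=0$ and $x^2=0$, so that
\[
\phi_v(u)\phi_v(u')=-2h\tau\,\bar u\,\bar u'=\phi_v(uu').
\]
We shall use the identities
\begin{equation}\label{timesp}
p\,\phi_v(A)=0,\qquad p\,\phi_v(u)=hpx\int_Nu\theta .
\end{equation}

\smallskip
{\it Suppose that $v$ is trivalent,} with half-edge classes $\theta_1,\theta_2,\theta_3$. Let $T_1,T_2,T_3$ be elliptic curves, with bases $x_r,y_r$ of $H^1(T_r)$ as above. Put
\[
B_v=T_1\times T_2\times T_3,\qquad S_v=\PP^1\times B_v,\qquad \epsilon_v=hy_1y_2y_3,\qquad a_v=3,
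\]
and define
\begin{equation}\label{node}
\phi_v(A)=\phi_v(\pt_N)=0,\qquad \phi_v(u)=h\sum_{r=1}^3x_r\int_Nu\theta_r\quad(u\in V).
\end{equation}
This is a ring homomorphism because $h^2=0$.

\smallskip
In both cases Lemma \ref{realize} gives a map $f_v\colon S_v\to N$ which induces $\phi_v$, up to a nonzero factor in each degree. Let $\beta_v$ be the class of a general fiber of $S_v\to B_v$. Choose an ample integral class $H_v$ on $S_v$. For trivalent $v$, take it to be a combination of $h$ and the $x_ry_r$. After adding a multiple of $h$, we may assume that $d_v=H_v\cdot\beta_v$ satisfies
\[
9d_v-4d_v'=2-7a_v
\]
for some integer $d'_v$. Choose $g_v\colon S_v\to F$ with $g_v^*H=H_v$ and $g_v^*G=d'_vh$.

Give $X=F\times N$ a K\"ahler form in the class $H-\varepsilon G+\varepsilon A$, with $\varepsilon>0$ small. The pullback of this class by $(g_v,f_v)$ is a K\"ahler class on $S_v$. We have $\dim X=11$ and $\dim S_v=4$. By Lemma \ref{hprinciple}, the maps $(g_v,f_v)$ are homotopic to a symplectic embedding of the K\"ahler manifold $S=\coprod_vS_v$. Its normal bundle has rank $c=7$. Since $f_v^*A\cdot\beta_v=0$,
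\begin{equation}\label{normal}
c_1(\cN)\cdot\beta_v=9d_v-4d'_v-2=-7a_v .
\end{equation}

Let $M_k$ be a small symplectic blowup of $X$ along $S$. It is a closed simply connected symplectic manifold of real dimension $22$. Let $\tilde\beta\in H_2(M_k)$ be the class whose $E$-degree over $S_v$ is $1-a_v$ and for which
\begin{equation}\label{class}
\rho_*\tilde\beta=(3k-3)\,\ell+\sum_vi_*\beta_v .
\end{equation}

\begin{theorem}\label{main}
The primary invariants of $M_k$ have the following properties.
\begin{enumerate}
\item[(i)] If an invariant with homogeneous insertions has $r\ge2$ point insertions and is nonzero, then it has at least $r$ odd insertions, and $r\le12k$.
\item[(ii)] The invariant in the class $\tilde\beta$ with $k$ point insertions and one insertion $j_*\epsilon_v$ for each node $v$ is nonzero.
\end{enumerate}
\end{theorem}

\begin{proof}
Use a basis of $H^*(X)$ consisting of homogeneous classes $\varphi\otimes\nu$, where $\nu$ is $1$, $A$, $A^2$, $\pt_N$ or an element of the symplectic basis of $V$. We call $\nu$ the {\it label} of the class. The labels at the two ends of an edge of a cluster are dual to each other. So $1$ faces $\pt_N$, and an odd label faces an odd label. We call an edge {\it odd} in the latter case.

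Expand the invariant by Theorem \ref{tree}, and consider a nonzero term. The points lie on $X$-vertices, and the labels obey two rules.

\begin{enumerate}
\item[(a)] If an $X$-vertex has a label $\pt_N$, on an edge or on a marking, then all its other labels are $1$. If it has an odd label, then it has exactly two, and the others are $1$.
\item[(b)] If a cluster receives the label $\pt_N$ along an edge, then it lies over $S_v$ for a leaf $v$. It has at most one odd edge, and it receives the label $1$ along all remaining edges.
\end{enumerate}

Rule (a) follows from \eqref{product}. In (b), the node $v$ is a leaf by \eqref{node}. By \eqref{leaf} the cluster receives a multiple of $p\in H^*(B_v)$, and by Lemma \ref{local} this factor can be moved to any other edge. By \eqref{timesp}, it kills the labels $A$, $A^2$ and $\pt_N$, and turns an odd label into a multiple of $x$. Two factors $x\in H^*(B_v)$ give zero.

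(i) For a leaf $v$, choose a homogeneous basis of $H^*(S_v)$ consisting of $1,h,y,hy$ and of classes annihilated by $px$. By multilinearity, we may assume that all insertions belong to a basis adapted to \eqref{cohomology} and to these choices. Consider the $12k$ odd basis elements
\begin{equation}\label{tokens}
j_*(\xi^by),\quad j_*(\xi^bhy),\qquad 0\le b\le5,\quad v\ \text{a leaf}.
\end{equation}

\noindent{\bf Claim 1:} To each point marking $z$ one can assign a cluster $C(z)$ which receives the label $\pt_N$, has an odd edge, and carries one of the insertions \eqref{tokens}. Different points are assigned different clusters.

By (a), different points lie on different $X$-vertices. Walk from the vertex of $z$ towards the vertex of another point. By (a), the first cluster we enter receives $\pt_N$. Suppose that we leave it by an edge along which it receives $1$. Then the next $X$-vertex receives $\pt_N$. So this vertex carries no point, and the next cluster again receives $\pt_N$.

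The walk ends at a vertex which carries a point. By (b), we must therefore reach a cluster which we enter along $\pt_N$ and leave by an odd edge. Let $C(z)$ be the first one. Each cluster met so far receives $\pt_N$ along exactly one edge, and each $X$-vertex met so far has exactly one label $\pt_N$. Following these labels from $C(z)$ leads back to $z$. Hence $C(z)$ determines $z$.

The cluster $C(z)$ has exactly one odd edge, so by parity it carries an odd marking. By \eqref{timesp} and Lemma \ref{local}, this marking is not annihilated by $px$. The restriction of any odd class of $X$ is annihilated by $px$. So the marking is one of \eqref{tokens}, and the claim follows.

Thus at least $r$ of the insertions are among the classes \eqref{tokens}. A primary invariant in which an odd class is repeated is zero. Hence $r\le12k$, which proves (i).

(ii) Let $C_v$ be the cluster which carries $\epsilon_v$. It has no other marking. By Claim 1, $z\mapsto C(z)$ is a bijection from the $k$ points to the clusters $C_v$ of the leaves.

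\noindent{\bf Claim 2:} For trivalent $v$, the cluster $C_v$ has exactly three odd edges. They supply the factors $x_1$, $x_2$ and $x_3$.

Let $\sigma_r$ be the involution of $S_v$ given by $-1$ on $T_r$. The Chern character of $\cN|_{S_v}$ is a polynomial in $h$ and $H_v$, so it is fixed by $\sigma_r$. The group $K^0(S_v)$ is torsion free and the rank of $\cN$ exceeds $\dim S_v$. Therefore $\sigma_r^*\cN\cong\cN$. By deformation invariance, all vertices over $S_v$ are invariant under $\sigma_r$.

The classes pulled back from $F$ are fixed by $\sigma_r$, while $\epsilon_v$ changes sign. By \eqref{node}, each $x_r$ must then be supplied by an odd number of edges. By $H^*(B_v)$-linearity it is supplied by at most one. This proves the claim.

Call an edge of $C_v$ {\it special} if it is odd or if $C_v$ receives $\pt_N$ along it. Thus $C_v$ has $a_v$ special edges. Together with $\epsilon_v$ they supply the class $pxy$ or $\pm x_1y_1x_2y_2x_3y_3$, which is $\pm\pt_{B_v}$. By Lemma \ref{local}(ii), we may compute $C_v$ over a general fiber $\PP^1$ of $S_v\to B_v$.

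On this fiber, the class received along a special edge is a multiple of $h\cdot g_v^*\varphi$, with $\varphi\in H^*(F)$. This has two consequences. First, $\varphi$ has degree zero. So the $X$-vertex at the other end receives a class with $F$-factor $\pt_F$, and has $H$-degree at least one. Second, $C_v$ is not vertical, because $h^2=0$. So its $S$-class is a positive multiple of $\beta_v$.

\noindent{\bf Claim 3:} The only clusters are the $C_v$, all their edges are special, and $C_v$ has $S$-class $\beta_v$. There are $k$ $X$-vertices $\langle\pt_X,\pt_F\otimes1\rangle_\ell$, one attached to each $C(z)$. The other $X$-vertices are $2k-3$ vertices $\langle\pt_F\otimes u,\pt_F\otimes u'\rangle_\ell$ with $u,u'\in V$.

We count $H$-degrees. Those of the $X$-vertices are nonnegative. So are those of the clusters, and since $H_v$ is ample, a cluster of $H$-degree zero is vertical. The cluster $C_v$ has $H$-degree at least $d_v$. The $k$ vertices carrying the points have $H$-degree at least one.

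There are $k+3(k-2)=4k-6$ odd special edges. By (a), they end on at least $2k-3$ further $X$-vertices, each of $H$-degree at least one. These lower bounds add up to $3k-3+\sum_vd_v$, which is the $H$-degree of \eqref{class}. So all of them are attained, and everything else has $H$-degree zero.

In particular there are exactly $2k-3$ further vertices, and each meets two odd special edges. The edge along which $C(z)$ receives $\pt_N$ ends on an $X$-vertex of positive $H$-degree. By the proof of Claim 1, this vertex has a label $\pt_N$ and carries no point other than $z$. So it is the vertex of $z$.

Each of our $3k-3$ vertices thus has $H$-degree one and two insertions with $F$-factor $\pt_F$. Hence its class is $\ell$. Without any $\psi$-classes, the weights of these two insertions add up to $10+7$ or to $\frac{17}2+\frac{17}2$. This already equals $n-3+c_1(X)\cdot\ell=17$. By \eqref{dim} and \eqref{weight}, the vertex has no other edges and no $\psi$-classes.

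These vertices and the $C_v$ account for the whole class \eqref{class}. An $X$-vertex has positive area, so there are no others. Since the tree is connected, there are no other clusters or edges. This proves the claim.

It remains to add up the terms. Sum over the labels of the odd edges. By \eqref{timesp} and \eqref{node}, the cluster $C_v$ sends the classes $\theta$ of the half-edges at $v$ to its odd edges, one to each. A vertex joining two odd edges then contributes $\pm\int_N\theta\theta'$. This is nonzero exactly when the two half-edges form an edge of $\Gamma$. So the clusters are joined in the pattern of $\Gamma$, and in no other way.

By \eqref{normal}, the sum over all possible clusters $C_v$ is $\kappa_{a_v}$ times a nonzero constant coming from $f_v^*$. Finally, the points can be matched with the leaves in $k!$ ways. These give equal contributions, since the point class is even. So the invariant is a nonzero multiple of $k!\prod_v\kappa_{a_v}$, and it is nonzero by Lemma \ref{kappa}.
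\end{proof}

\begin{corollary}\label{cor}
The manifold $M_k$ is $k$-point rationally connected and is not $(12k+1)$-point rationally connected. Hence, among closed simply connected symplectic $22$-manifolds, there are infinitely many $k$ for which $k$-point rational connectedness does not imply $(k+1)$-point rational connectedness.

Moreover, all primary invariants of $M_k$ with two point insertions and only even insertions vanish, and $\pt*\pt=0$ in the small quantum cohomology of $M_k$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the largest number of point insertions in a nonzero invariant of $M_k$ lies between $k$ and $12k$. These numbers are finite and unbounded. The last statement follows from Theorem \ref{main}(i), since the invariants in question, including every $\langle\pt,\pt,\gamma\rangle_\beta$, have fewer than two odd insertions.
\end{proof}

Corollary \ref{cor} contrasts with the theorem of Koll\'ar, Miyaoka and Mori, and with the even two-point invariants found on threefolds in \cite{W-Z}. The upper bound uses the skew-symmetry of odd insertions, so it concerns primary invariants, as does the definition of $k$-point rational connectedness. We have not determined the exact maximal number of points on $M_k$. We also do not know whether a nonzero two-point invariant with only even insertions forces $k$-point rational connectedness for all $k$.

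\begin{thebibliography}{DGMS}

\bibitem[Cai]{Cai} J. Cai, {\it The quartic threefold is symplectically irrational}, arXiv:2605.29143.

\bibitem[Cle]{Clemens} H. Clemens, {\it Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 629--636.

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, {\it Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975), 245--274.

\bibitem[E-M]{E-M} Y. Eliashberg, N. Mishachev, {\it Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[Gro]{Gromov} M. Gromov, {\it Partial differential relations}, Springer, 1986.

\bibitem[Hu]{Hu} J. Hu, {\it Gromov-Witten invariants of blow-ups along points and curves}, Math. Z. 233 (2000), 709--739.

\bibitem[H-L-R]{H-L-R} J. Hu, T.-J. Li, Y. Ruan, {\it Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008), 231--275.

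\bibitem[H-R]{H-R} J. Hu, Y. Ruan, {\it Positive divisors in symplectic geometry}, Sci. China Math. 56 (2013); arXiv:0802.0590.

\bibitem[I-P]{I-P} E. Ionel, T. Parker, {\it The symplectic sum formula for Gromov-Witten invariants}, Ann. of Math. 159 (2004), 935--1025.

\bibitem[Iri]{Iritani} H. Iritani, {\it Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[Kol]{Kollar} J. Koll\'ar, {\it Low degree polynomial equations: arithmetic, geometry and topology}, European Congress of Mathematics (Budapest, 1996), Vol. I, Birkh\"auser, 1998, 255--288.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka, S. Mori, {\it Rationally connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.

\bibitem[L-R]{L-R} A.-M. Li, Y. Ruan, {\it Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds}, Invent. Math. 145 (2001), 151--218.

\bibitem[L-P]{L-P} T.-J. Li, L. Pusey-Nazzaro, {\it FOP invariants, symplectic rational connectedness and the order of the fundamental group}, arXiv:2612.31777.

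\bibitem[M-P]{M-P} D. Maulik, R. Pandharipande, {\it A topological view of Gromov-Witten theory}, Topology 45 (2006), 887--918.

\bibitem[McD]{McDuff} D. McDuff, {\it Examples of simply-connected symplectic non-K\"ahlerian manifolds}, J. Differential Geom. 20 (1984), 267--277.

\bibitem[M-S]{M-S} D. McDuff, D. Salamon, {\it $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[M-T]{M-T} D. McDuff, S. Tolman, {\it Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006), 72826.

\bibitem[Rua]{Ruan} Y. Ruan, {\it Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999), 161--231.

\bibitem[Sei]{Seidel} P. Seidel, {\it $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997), 1046--1095.

\bibitem[Shi]{Shiga} H. Shiga, {\it Rational homotopy type and self maps}, J. Math. Soc. Japan 31 (1979), 427--434.

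\bibitem[Sul]{Sullivan} D. Sullivan, {\it Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.

\bibitem[Tau]{Tausik} N. Tausik, {\it Gromov-Witten nonvanishing and symplectic deformations of toric varieties}, arXiv:2611.13422.

\bibitem[Tia]{Tian} Z. Tian, {\it Symplectic geometry of rationally connected threefolds}, Duke Math. J. 161 (2012), 803--843.

\bibitem[Voi]{Voisin} C. Voisin, {\it Rationally connected 3-folds and symplectic geometry}, Ast\'erisque 322 (2008), 1--21.

\bibitem[Wu]{Wu} J. Wu, {\it Point descendants and symplectic deformations}, arXiv:2612.42605.

\bibitem[W-Z]{W-Z} Wu, Zhou, {\it Two-point Gromov-Witten nonvanishing on rationally connected threefolds}, arXiv:2612.19970.

\end{thebibliography}

\end{document}
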